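\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Rem}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[De Giorgi's conjecture for a water wave problem]
{De Giorgi's conjecture for a Dirichlet to Neumann problem related to water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\mathcal L_au+W'(u)=0$ in $\R^n$, where $\mathcal L_a$ is the Dirichlet to Neumann operator of a fluid of finite depth and density $y^a$, and $W$ is an even double-well potential. For every $a\in(-1,1)$, we prove that bounded stable solutions are one-dimensional if $n\le7$, and that bounded monotone solutions are one-dimensional if $n\le8$. Nothing is assumed on the growth of the energy or on the limits at infinity.
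\end{abstract}

\maketitle

\section{Introduction}

This article is about the rigidity of phase transitions on the surface of a fluid of finite depth, whose density is a power of the distance from the surface. We obtain two classification results. The first one concerns stable solutions. The second one concerns monotone solutions, and settles the analogue of De Giorgi's conjecture for this model up to dimension eight.

We now describe the setting. Given $a\in(-1,1)$, we consider bounded weak solutions of
\begin{equation}\label{main}
\begin{cases}
\dv(y^a\nabla v)=0&\text{in }\R^n\times(0,1),\\
v_y=0&\text{on }\{y=1\},\\
\displaystyle-\lim_{y\to0}y^av_y+W'(v)=0&\text{on }\{y=0\}.
\end{cases}
\end{equation}
The trace $u=v(\cdot,0)$ then solves $\mathcal L_au+W'(u)=0$, where $\mathcal L_au=-\lim_{y\to0}y^av_y$. Throughout the paper, $W$ is smooth and even, and
\begin{equation}\label{W}
W(1)=0,\qquad W'<0\text{ in }(0,1),\qquad W'>0\text{ in }(1,\infty),\qquad W''(0)<0<W''(1)=:\mu .
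\end{equation}
The model case is $W(u)=(1-u^2)^2/4$. A solution is \emph{stable} if
\[
Q(\xi):=\int_{\R^n\times(0,1)}y^a|\nabla\xi|^2+\int_{\R^n}W''(u)\,\xi(x,0)^2\ge0
\qquad\text{for all }\xi\in C^1_c(\R^n\times[0,1]).
\]
When $n=1$ there is a solution $G(t,y)$ that is odd in $t$ and increases from $-1$ to $1$, see Lemma~\ref{layer}. We call it the \emph{layer}, and we write $g=G(\cdot,0)$.

The symmetry problem for \eqref{main} was first considered by de la Llave and Valdinoci~\cite{DV}, who treated monotone solutions for $n=2$ and $a=0$. Cinti, Miraglio and Valdinoci~\cite{CMV} covered, for all $a$ and for general nonlinearities, stable solutions for $n=2$ and monotone or minimizing solutions for $n=3$. See also the survey~\cite{DMV}. Miraglio and Valdinoci~\cite{MV} then computed the symbol of $\mathcal L_a$. It behaves like $|\xi|^{2s}$, with $2s=1-a$, at high frequencies, but like $|\xi|^2$ at low frequencies. This suggests that entire solutions should be as rigid as those of the classical Allen--Cahn equation, whatever the value of $a$. Our first result confirms it.

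\begin{theorem}\label{stable}
Let $a\in(-1,1)$ and $n\le7$. Every bounded stable solution of \eqref{main} is either $\pm1$ or of the form $G(e\cdot x-t_0,y)$, with $e\in\mathbb S^{n-1}$ and $t_0\in\R$.
\end{theorem}

The second result is De Giorgi's conjecture for $\mathcal L_a$, with no assumption on the limits of $u$.

\begin{theorem}\label{monotone}
Let $a\in(-1,1)$ and $n\le8$. Every bounded solution of \eqref{main} with $\partial_{x_n}u>0$ is of the form $G(e\cdot x-t_0,y)$.
\end{theorem}

For the classical equation, the conjecture was proved for $n=2,3$ in \cite{GG,AC}, and for $n\le8$ under a limit assumption by Savin~\cite{Sa}. Stable solutions were recently classified for $n=3$ in \cite{L1,CFFFS}, and for $n\le7$ under an energy bound in \cite{L2}. The preprint \cite{OAI} obtains the analogues of both our theorems for $\Delta u=u^3-u$, where the two dimensions are optimal \cite{DKW,PW}. See also \cite{LZ}, and \cite{Fr} for $(-\Delta)^s$ with $s\ge1/2$. None of these works applies to $\mathcal L_a$. In particular, \cite{OAI} builds on Modica's gradient bound and on the resulting monotonicity formula, which we do not have here. Our results also include the range $s<1/2$. We do not discuss counterexamples in higher dimensions.

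Our proof of Theorem~\ref{stable} does not go through a bound of surface order for the energy, nor through a blow-down to a cone. It uses instead the recent stable Bernstein theorem of Hong, Li and Wang.

\begin{theorem}[{\cite[Theorem 1.1]{HLW}}]\label{HLW}
The image of a complete, connected, two-sided, stable minimal immersion of a six-dimensional manifold without boundary in $\R^7$ is a hyperplane.
\end{theorem}

The main geometric point is the following. Let $k_+$ and $k_-$ be the curvatures of the largest balls touching an embedded minimal hypersurface from its two sides. Adding the two-point inequalities of Andrews~\cite{An} and Brendle~\cite{Br} for $k_\pm$, one finds that
\begin{equation}\label{idea}
\Delta\tau\le|A|^2\tau,\qquad\text{where }\tau=(k_++k_-)^{-1}.
\end{equation}
This makes $\tau^{-\alpha}$ an effective test function for stability whenever $0<\alpha<1+\sqrt2$. A ball of radius $\Lambda$ in a six-dimensional hypersurface has capacity $\Lambda^4$, so any $\alpha>2$ suffices to rule out the regions where the solution is far from a layer.

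The idea of combining stability with a penalized radius of touching balls, and with regularity at nearly that radius, comes from \cite{OAI}. The use of the Toda system and of Farina's test functions~\cite{Fa} to control close sheets follows Wang and Wei~\cite{WW}, see also \cite{CDSV}. The passage to Theorem~\ref{monotone} follows the scheme of \cite{AAC,JM,Sa}. All these steps are carried out below for \eqref{main}.

\subsection*{Structure of the paper}
Section~\ref{s2} contains the basic estimates. In Sections~\ref{s3} and~\ref{s4} we transfer the equation and the stability inequality to the zero set of $u$. Close sheets are treated in Section~\ref{s5}, and our version of \eqref{idea} in Section~\ref{s6}. Theorems~\ref{stable} and~\ref{monotone} are proved in Sections~\ref{s7} and~\ref{s8}. A linear estimate is postponed to the appendix.

\section{The layer solution and two comparison results}\label{s2}

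From now on, ``solution'' means bounded stable solution of \eqref{main}. Constants never depend on the solution. We set $Z=\{u=0\}$ and $\delta=\dist(\cdot,Z)$. We often meet the linear problem
\begin{equation}\label{lin}
\dv(y^a\nabla w)=0,\qquad w_y(x,1)=0,\qquad-\lim_{y\to0}y^aw_y+c(x)w(x,0)=f(x).
\end{equation}
For bounded $c$ and $f$, it has H\"older estimates up to the boundary, also when the first equation has a right-hand side $O(y^a)$. If $f=0$, nonnegative solutions satisfy the Harnack inequality up to the boundary. See \cite{FKS} and \cite[Section 4]{CS}. For smooth $c$, difference quotients give
\begin{equation}\label{est}
\sup_{B_1\times(0,1)}|\nabla_x^kw|\le C\Big(\sup_{B_2\times(0,1)}|w|+\|f\|_{C^k(B_2)}\Big).
\end{equation}
In the same way, all the $x$-derivatives of a solution are bounded.

For $M>0$, let $\lambda_k^2$ and $e_k$ be the eigenvalues and orthonormal eigenfunctions in $L^2((0,1),y^a)$ of the form $\int y^a(e')^2+Me(0)^2$. If $w$ is bounded and solves \eqref{lin} with $c=M$, its $k$-th coefficient is $e_k(0)(\lambda_k^2-\Delta)^{-1}f$. Hence $w(\cdot,0)=\K*f$, where $\K$ is the kernel of $\sum e_k(0)^2(\lambda_k^2-\Delta)^{-1}$. It is positive and radially decreasing, with mass $1/M$ and a finite exponential moment. Taking $M$ large, we obtain
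\begin{equation}\label{int}
u=\K*F(u),\qquad F(t):=Mt-W'(t),\qquad F'>0 .
\end{equation}
By \eqref{W} this implies $|u|\le1$. So $M$ can be fixed in \eqref{int}, and the set of solutions is compact under local convergence. In what follows, $\lambda_k$ and $e_k$ refer to the choice $M=\mu$, with $e_1>0$, and
\[
\lambda:=\lambda_1,\qquad N(t):=W'(t)+\mu(1-t)=O((1-t)^2).
\]

\begin{lemma}\label{decay}
Let $\bar w=e_1(0)(\lambda^2-\Delta)^{-1}N(u)$. For every $\lambda'<\lambda$ and some $\lambda''>\lambda$, in $\{u>0\}$ we have
\[
1-v+|\nabla_xv|\le Ce^{-\lambda'\delta},\qquad\|1-v(x,\cdot)-\bar w(x)e_1\|_{L^2(y^a)}\le Ce^{-\lambda''\delta}.
\]
\end{lemma}

\begin{proof}
By \eqref{int}, the infimum of a nonnegative solution is $0$ or $1$. In the first case a sequence of translates converges to $0$, which is unstable. By compactness, $u\to1$ as $\delta\to\infty$ in $\{u>0\}$.

The function $\bar w$ is the first coefficient of $1-v$, so it is comparable to $1-v$ by the Harnack inequality. Thus $\Delta\bar w=(\lambda^2+O(\bar w))\bar w$, and the first estimate follows from the maximum principle and \eqref{est}. If $\lambda<\lambda''<\min\{2\lambda,\lambda_2\}$, then $|N(u(x+z))|\le Ce^{\lambda''(|z|-\delta(x))}$. So the $k$-th coefficient is at most $C|e_k(0)|\lambda_k^{-2}e^{-\lambda''\delta}$ for $k\ge2$, which gives the second estimate.
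\end{proof}

\begin{lemma}\label{layer}
For $n=1$ there is an odd solution $G$ with $G_t>0$. As $t\to+\infty$, the function $e^{\lambda t}(1-G)$ converges to $c_0e_1(y)$, together with its $t$-derivatives, where
\begin{equation}\label{c0}
2\lambda c_0=e_1(0)\int_\R e^{\lambda t}N(g(t))\,dt>0.
\end{equation}
\end{lemma}

\begin{proof}
The map $u\mapsto\K*F(u)$ preserves oddness, monotonicity, and the order of odd functions on $\{t>0\}$. For small $\e,c>0$ we have $F(t)\ge(M+c)\min\{t,\e\}$ on $[0,1]$. So the map also preserves the inequality $u\ge(\e\sin\xi t)_+$ on $\{t>0\}$, if $\xi>0$ is small. The iterates of the sign function therefore converge to a nonzero, odd, nondecreasing solution $g$ of \eqref{int}. Its extension has $G_t>0$, hence it is stable. By Lemma~\ref{decay}, $\bar w''=(\lambda^2+O(e^{-\lambda't}))\bar w$, so $e^{\lambda t}\bar w$ has a positive limit $c_0$. The definition of $\bar w$ gives \eqref{c0}, and Lemma~\ref{decay} with \eqref{est} gives the convergence.
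\end{proof}

We set
\[
\sigma:=\iint y^aG_t^2\,dt\,dy,\qquad c_1:=2\lambda^2c_0^2/\sigma .
\]
Since $F'\le M-\mu/2$ near $\pm1$, there are $\e_0,\gamma,c,T>0$ with the following property. Let $d$ be $1$-Lipschitz with $|d(z)|\ge T$, and let $\beta>0$ satisfy $|\nabla\log\beta|\le\gamma$. Then
\begin{equation}\label{tail}
\begin{gathered}
g(d)-u\le\min\{\beta,\e_0\}\ \text{ in }B_r(z)\\
\text{implies}\qquad\K*\big(F(g(d))-F(u)\big)(z)\le(1-c)\beta(z)+Ce^{-cr}.
\end{gathered}
\end{equation}
The next two lemmata are sliding arguments in the spirit of \cite{Sa,HLSWW}.

\begin{lemma}\label{ball}
If $u>0$ in $B_r(x_0)$, with $r$ large, then $u\ge g(r-|x-x_0|)-C/r$ in $\R^n$. If moreover $p\in Z\cap\partial B_r(x_0)$ and $\nu$ is the inner normal at $p$, then for every $K>0$
\[
\|u-g(\nu\cdot(x-p))\|_{C^2(B_K(p))}\le C_K/r .
\]
\end{lemma}

\begin{proof}
Let $d_t=r-t-|x-x_0|$ and $\beta_t=\sup(g(d_t)-u)$, for $0\le t\le t_0$, where $t_0$ is a large constant. By Taylor's formula, $g(d_t)=\K*F(g(d_t))+O(1/r)$. By \eqref{tail} there is $C_1$ such that, if $C_1/r<\beta_t\le\e_0$, the supremum is attained at a point $z$ with $|d_t(z)|\le T$. By Lemma~\ref{decay} we have $\beta_{t_0}\le\e_0$, and $u>g(d_{t_0})$ where $|d_{t_0}|\le T$. Hence $\beta_{t_0}\le C_1/r$.

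Suppose that $\beta_t=2C_1/r$ for some $t$, and take the largest such $t$. The function $\psi=u-g(d_t)+\beta_t\ge0$ vanishes at $z$, and $\psi=\K*(q\psi)+O(1/r)$ with $0\le q\le C$. So $\tilde\psi=\K*(q\psi)+1/r$ is comparable to $\psi+1/r$. Its extension solves \eqref{lin} with $f=0$ and bounded $c$. The Harnack inequality gives $\psi\le C/r$ in $B_{T+t_0}(z)$. Evaluating at a point of $\partial B_r(x_0)$, we get $t\le C/r$. This proves the first claim.

The same Harnack argument, now centered at $p$, bounds $v-G(\nu\cdot(x-p),y)$ by $C_K/r$ in $B_{K+2}(p)\times(0,1)$. We conclude by \eqref{est}.
\end{proof}

\begin{lemma}\label{visc}
Let $r_j\to\infty$, $\inf\theta_j>0$ and $\theta_j/r_j\to0$. Let $u_j$ be solutions such that, in $B'_{r_j}\times(-r_j,r_j)$, we have $\pm u_j>0$ for $\pm x_n>\theta_j$. Suppose that the sets $\{(x'/r_j,x_n/\theta_j)\}$, with $x$ ranging over the zeros in this cylinder, converge in the Hausdorff sense. Let $h^+(\xi)$ and $h^-(\xi)$ be the largest and the smallest height of the limit over $\xi\in B_1'$. Then $h^+$ and $-h^-$ are subharmonic.
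\end{lemma}

\begin{proof}
Suppose that a quadratic polynomial $q$ with $\Delta q<0$ touches $h^+$ strictly from above at $\xi_0$, in a ball $B'_{3\varsigma}(\xi_0)$. We drop the index $j$ and set $k=\theta/r^2$. Over $B'_{2\varsigma r}(r\xi_0)$, a vertical translate of the graph of $\theta q(x'/r)$ touches $Z$ from above. Outside $B'_{\varsigma r/2}(r\xi_0)$ it stays at distance $c\theta$ from $Z$. Let $d$ be the signed distance to this graph, positive above it, and let $U=B'_{\varsigma r}(r\xi_0)\times(-r/2,r/2)$. In $U$ we have $\Delta d\ge ck$, and Taylor's formula gives
\begin{equation}\label{sub}
\K*F(g(d-t))-g(d-t)=\omega(d-t)\,\Delta d+o(k),
\end{equation}
where $\omega(t)=\frac12\int\K(z)z_1^2(F\circ g)'(t+z_n)\,dz>0$.

Fix a small $t_0>0$. By Lemma~\ref{ball}, $u\ge g(d)-o(1)$ within distance $cr$ of $U$, and $u\ge g(d+2t_0)-o(1)$ within distance $cr$ of $\partial U$. For $|t|\le t_0$ let
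\[
\Theta(t)=\max_{\overline U}\frac{g(d-t)-u}{\beta},\qquad\beta=\e k+\e e^{-\gamma\dist(\cdot,\R^n\setminus U)}.
\]
If $\Theta(t)\ge1$, then \eqref{tail} and \eqref{sub} show that the maximum point $z$ has $|d(z)-t|\le T$. Consequently $t\ne t_0$ and $\dist(z,\partial U)\ge cr$. Since $\Theta(-t_0)>1$, there is $t$ with $\Theta(t)=1$. At the corresponding point $\beta(z)\le2\e k$, and \eqref{int} with \eqref{sub} gives $0<g(d(z)-t)-u(z)\le C\e k-ck$. This is impossible for small $\e$. The argument for $h^-$ is symmetric.
\end{proof}

\section{The equation of the zero set}\label{s3}

In this section we compute the mean curvature of $Z$. At regular points we set $\nu=\nabla u/|\nabla u|$, $A=-\nabla\nu$ and $H=\tr A$, so that the mean curvature vector is $H\nu$.

For $x\in\R^n$, let $\rho(x)$ be the supremum of the numbers $r>1$ such that every $z\in Z\cap B_r(x)$ satisfies
\begin{equation}\label{rho}
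\nabla u(z)\ne0,\qquad|A(z)|\le1/r,\qquad Z\cap B_t(z)\text{ is connected for all }t\le\lambda^{-1}\log r.
\end{equation}
If there is no such $r$, we set $\rho(x)=1$. Either $\rho\equiv\infty$, or $\rho$ is $1$-Lipschitz, and in any case $\delta\le\rho$. If $\rho\equiv\infty$, then $Z$ is empty or a hyperplane, and $v$ is $\pm1$ or a layer by Lemmata~\ref{decay} and~\ref{ball}. We write $Z_L=Z\cap\{\rho>L\}$, with $L$ large.

Fix a small $c_*>0$. For $x\in Z_L$, we call \emph{sheets} the components of $Z\cap B_{c_*\rho(x)}(x)$. The one through $x$ is a graph. Let $\ell(x)$ be the minimum between $c_*\rho(x)$ and the distance from $x$ to the other sheets. If $\ell<c_*\rho$, let $x^*$ be a nearest point on another sheet. Let $\ell_\pm(x)\in(0,\infty]$ be the first $t>0$ with $x\pm t\nu\in Z$, and set
\[
V=e^{-\lambda\ell}\le C/\rho,\qquad V_\pm=e^{-\lambda\ell_\pm}\le V.
\]
Since sheets are disjoint and have curvature at most $1/\rho$,
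\begin{equation}\label{angle}
\text{tangent planes at two points at distance $d\le c_*\rho$ form an angle }O(\sqrt{d/\rho}).
\end{equation}
In particular, $\max V_\pm=(1+o(1))V$ if $\ell\le\log^2\rho$. By Lemma~\ref{ball}, $v(x+\cdot)$ converges locally to a layer as $\rho(x)\to\infty$, for $x\in Z$. Finally, we introduce
\[
m=\int_0^1y^a|\nabla_xv|^2\,dy,\qquad\A=\int_0^1y^a\Big(|\nabla\nabla_xv|^2-\big|\nabla|\nabla_xv|\big|^2\Big)dy .
\]

\begin{proposition}\label{toda}
Let $x\in Z$, $r\le\rho(x)$ and $l=\log^2r$. Let $\bar A$ be the supremum of $|A|$ on the component $D_x$ of $Z\cap B_{2l}(x)$ through $x$, and let $\Rem=r^{-0.9}\bar A^2+r^{-101}$. As $r\to\infty$, at the point $x$ we have
\begin{equation}\label{H}
|H+c_1(V_+-V_-)|\le o(1)V+\Rem,\qquad|\nabla H|\le r^{-0.49}V+\Rem,
\end{equation}
and, for bounded $t$,
\begin{equation}\label{Alow}
\A(x+t\nu)\ge|A|^2\int_0^1y^aG_t^2(t,y)\,dy-o(1)V-\Rem.
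\end{equation}
If in addition $\ell(x)\ge r$, then for a constant $c>0$
\begin{equation}\label{iso}
|H|+|\nabla^2A|\le r^{-3+o(1)},\qquad|\nabla A|\le r^{-2+o(1)},\qquad|\nabla^2H|\le r^{-3-c}.
\end{equation}
\end{proposition}

\begin{proof}
Let $x=0$, and use coordinates $(x',t)$ with $t$ in the direction of $\nu(0)$. The sheet through $0$ is a graph $t=h(x')$. We write $X\preceq Y$ if $|X|\le C_\e r^\e Y$ for every $\e>0$, and we denote by $\partial$ any derivative in $x'$. Set
\[
\alpha=\bar A+r^{-200},\qquad\hat V=e^{-\lambda\hat\ell}=\max\{V,r^{-200}\},\qquad E=\min\{1,\hat Ve^{\lambda|t|}\}.
\]
Then $\alpha+\hat V\le C/r$. All derivatives of $h$ are bounded, so by interpolation $\partial^kh\preceq\alpha$ in $B_l'$ for all $k\ge0$.

\textbf{Step 1.} We claim that $\nabla_x^k\partial v\preceq r^{-1/2}$ in $B_l$. By \eqref{angle}, $|\partial u|\le C\sqrt{l/r}$ on $Z\cap B_{4l}$. For $z\in B_{2l}$, consider the maximum of $|\partial v|e^{-|x-z|/\sqrt{\log r}}$. Suppose it is not $O(\sqrt{l/r})$. Then it is attained in $B_{3l}$. Normalizing there and passing to the limit, we find a bounded nonzero solution of the problem linearized either at $\pm1$ or at a layer. In the second case its trace vanishes on the zero set of the layer. The maximum principle and Lemma~\ref{linear} exclude both cases. The claim now follows from \eqref{est}.

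\textbf{Step 2.} The function $w=v-G(t,y)$ solves \eqref{lin} with $c=W''(g)$ and $f=-\N$, where
\[
\N=W'(g+w)-W'(g)-W''(g)w=O(w^2).
\]
We claim that $\nabla^k_xw\preceq\alpha+E$ in $B_{l/2}$. Given $\lambda'<\lambda$, take $\gamma$ as in Lemma~\ref{linear}, and let
\[
\omega=l^2\alpha+E^{\lambda'/\lambda}+\min\{1,e^{\gamma(|x|-l)}\},\qquad\Theta=\sup|w|/\omega .
\]
Given $\e>0$, for large $r$ we have $|w|\le\e$ wherever $\omega\le c_\e$. So $|\N|\le(C\e\Theta+C_\e)\omega$. By Lemma~\ref{linear}, the same bound holds for $w-P(x')G_t$, where $P=\sigma^{-1}\iint y^awG_t$. Since $|w|\le C\omega$ at $t=y=0$, it also holds for $PG_t$. Hence $\Theta\le C\e\Theta+C_\e$, and $\Theta$ is bounded. Taking $\lambda'$ close to $\lambda$ and using \eqref{est}, we obtain the claim.

In the next step we use Lemma~\ref{linear} in the same way: we replace $E$ by $E^{\lambda'/\lambda}$, add an exponential weight to localize, and shrink the ball by a fixed factor.

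\textbf{Step 3.} We denote by $w_e,w_o,\N_e$ the even and odd parts in $t$. Since $w_o$ is orthogonal to $G_t$, Lemma~\ref{linear} and \eqref{est} give $\nabla_x^kw_o\preceq\alpha^2+E$. Since $W$ is even and $g$ is odd, $\N_e=W'''(g)w_ew_o$ up to cubic terms. Therefore
\begin{equation}\label{Ne}
\partial^k\N_e\preceq\alpha^3+\alpha E+E^2\qquad\text{for }k\ge0.
\end{equation}
For $k\ge1$, Steps 1 and 2 also give $\partial^k\N\preceq r^{-1/2}(\alpha+E)$. We use this where $E\ge\alpha$, and \eqref{Ne} elsewhere, to get $\partial^k\N_e\preceq\alpha^3+r^{-1/2}E$. Let $\beta=\alpha^3+r^{-1/2}\hat V$. By Lemma~\ref{linear}, for bounded $x$ and $k\ge1$,
\begin{equation}\label{P}
\partial^k(w_e-PG_t)\preceq\beta,\qquad\partial^k\Delta P\preceq\beta,\qquad\sigma\Delta P=\int_\R\N g'\,dt.
\end{equation}
We expand the identity $u(x',h)=0$ in $h$, recalling that $g''(0)=0$. This gives $w_e(x',0,0)+g'(0)h\preceq\beta$, together with all derivatives. Likewise $H-\Delta h\preceq\alpha^3$. Thus, for $k\ge1$,
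\begin{equation}\label{HP}
\partial^k(h+P)\preceq\beta,\qquad H+\Delta P\preceq\beta,\qquad\partial^kH\preceq\beta.
\end{equation}
This proves the second estimate in \eqref{H}.

Moreover, for $i,j<n$ and bounded $x$, we have $v_{ij}+h_{ij}G_t\preceq\alpha^2+\hat V$, while $v_i,v_{it}\preceq\alpha+\hat V$ and $v_t\ge c$. The integrand of $\A$ dominates the squared norm of the restriction of $D_x^2v$ to $(\nabla_xv)^\perp$. This proves \eqref{Alow}.

\textbf{Step 4.} We compute the integral in \eqref{P} at $x'=0$. By \eqref{Ne}, the interval $|t|\le3\hat\ell/4$ contributes $\preceq\alpha^3+\alpha\hat V+\hat V^{5/4}$. For $t>3\hat\ell/4$ we have $\N=N(u)+O(e^{-\lambda t})$. Also, by Lemma~\ref{decay} and \eqref{angle},
\[
|N(u)|\le Ce^{-2\lambda't}+Ce^{-2\lambda'(\min\{\ell_+,l\}-t)_+}.
\]
If $\ell_+\le l$, then $u(0,\ell_+-t)\to g(t)$ for each $t$. By dominated convergence and Lemma~\ref{layer}, this half-line contributes
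\[
\lambda c_0e_1(0)V_+\int_\R e^{\lambda t}N(g(t))\,dt+o(\hat V)=\sigma c_1V_++o(\hat V).
\]
The other half-line gives $-\sigma c_1V_-+o(\hat V)$. Together with \eqref{HP}, this completes the proof of \eqref{H}.

\textbf{Step 5.} Let $\ell\ge r$. The previous steps give $\partial^kH\preceq r^{-3}$ in $B'_{r/2}$ for all $k\ge0$. Schauder estimates with a small H\"older exponent then yield the first two bounds in \eqref{iso}.

Let $r_1=r^{1/10}$. By Lemma~\ref{ball}, $|w|\le C(1+|x|^2)/r$. So $w$ and its $x$-derivatives are $O(r^{-4/5})$ in $B_{r_1}$. We claim that for every $q>0$ there are $k$ and $c>0$ such that $\partial^kw$ and its $x$-derivatives are $O(r^{-q})$ in $B_{cr_1}$.

Suppose that this holds for $(q,k)$, and take $k'$ large. Each term of $\partial^{k'}\N$ contains at least two factors that are $w$ or derivatives of $w$. Either one of them has order at least $k$, or there are more than $k'/k$ of them. Hence $\partial^{k'}\N=O(r^{-q-4/5})$. By Lemma~\ref{linear}, the same is true for $\partial^{k'}(w-PG_t)$ and $\Delta\partial^{k'}P$. So $\partial^{k'}P$ differs by $O(r^{-q-3/5})$ from a bounded harmonic function in $B'_{cr_1}$. High derivatives of this harmonic function are smaller than any given power of $1/r$. By interpolation, the claim holds with $q+1/2$, and thus for all $q$.

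We now differentiate the identity $g(h)+w(x',h,0)=0$ and count the factors in the same way. We obtain $\partial^kh=O(r^{-4})$ for all large $k$, hence $\partial^kH=O(r^{-4})$ for some $k$. Interpolating with $H\preceq r^{-3}$ in $B'_{cr_1}$, we find the last bound in \eqref{iso}.
\end{proof}

\section{The stability inequality on the zero set}\label{s4}

By stability, the linearized problem has a positive solution $\varphi$, see \cite{CMV}. As in \cite{BCN,AC}, the vector $\mathbf s=\nabla_xv/\varphi$ solves $\dv(y^a\varphi^2\nabla\mathbf s)=0$, with no flux through the boundary. We set
\[
\D=\int_0^1y^a\varphi^2|\nabla\mathbf s|^2\,dy=\A+\int_0^1y^a\varphi^2\big|\nabla|\mathbf s|\big|^2\,dy.
\]
Testing with $\mathbf s\,\zeta^2(x)$, we find a form of the inequality of Sternberg and Zumbrun~\cite{SZ}:
\begin{equation}\label{SZ}
\int\D\zeta^2\le2\int\sqrt{m(\D-\A)}\;|\zeta|\,|\nabla\zeta|.
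\end{equation}

\begin{lemma}\label{bad}
If $\rho(x)\le K$, then $\int_{B_{K+2}(x)}\D\ge c_K>0$.
\end{lemma}

\begin{proof}
Some zero $z\in B_{K+1}(x)$ violates \eqref{rho} with $r=K+1$. Suppose that $\int_{B_1(z)}\A\to0$ along a sequence of solutions, translated so that $z=0$. The limit is not constant, because $0$ is unstable. Its gradient $\nabla_xv$ has constant direction in an open set. By interior analyticity, the limit depends on one horizontal variable. In dimension one, \eqref{SZ} with a large cutoff gives $\D\equiv0$, so the limit is strictly monotone. By Lemma~\ref{ball} it is a layer. Hence \eqref{rho} holds at $0$ far along the sequence, a contradiction.
\end{proof}

Given $x_0\in\R^n$ and $R$ large, we use from now on the notation
\[
\eta=e^{-|x-x_0|/R},\qquad\bar\rho=\min\{\rho,R\},\qquad\B=\int_{\R^n}\rho^{-100}\eta^2\,dx.
\]
We apply Proposition~\ref{toda} with $r=\bar\rho(x)$, and we set $J=\bar\rho^{-0.1}\bar A^2$. Thus $\Rem=\bar\rho^{-0.8}J+\bar\rho^{-101}$. Notice that $Z_L$ has bounded area in each unit ball, since its sheets are separated.

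\begin{proposition}\label{stab}
Let $n\le7$ and $\e>0$. There are $c,C>0$ such that the following holds for $L$ large and $R\ge R_0(L)$. Let $\phi:Z\to[0,1]$ be locally Lipschitz along $Z_L$, and equal to a constant $\phi_0\in\{0,1\}$ where $\rho\le5L$. Let $\phi_*(x)=\min\{\phi(x),\phi(x^*)\}$ if $x^*$ is defined, and $\phi_*=0$ otherwise. Then
\begin{multline}\label{S}
c\phi_0\int_{\{\rho<L\}}\D\eta^2\,dx+\int_{Z_L}\Big((|A|^2+cV+J)\phi^2+2\lambda c_1V\phi_*^2\Big)\eta^2\\
\le\int_{Z_L}\Big((1+\e)|\nabla\phi|^2+CR^{-2}\phi^2\Big)\eta^2+o(1)\B+R^{-2},
\end{multline}
where $o(1)\to0$ as $L\to\infty$. Here the integral $\B$ can be restricted to $\{\dist(\cdot,\operatorname{supp}\phi)\le2\rho\}$.
\end{proposition}

\begin{proof}
It suffices to prove \eqref{S} with $1+C\e$ in place of $1+\e$. We choose $T$ large and $\e_1$ small in terms of $\e$, and then $L$ large.

\textbf{Step 1.} Let $\pi$ be a nearest point projection on $Z$. Let $\zeta$ be the mollification of $\phi\circ\pi$ at scale $\e_1$. Since $\delta\le\rho$, we have $\zeta=\phi_0$ in $\{\rho\le2L\}$, and $\zeta=0$ where $\dist(\cdot,\operatorname{supp}\phi)>2\rho$. By \eqref{SZ} and Young's inequality,
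\begin{multline}\label{split}
\int\Big(\e\D+(1-\e)\A1_{\{\delta\le T\}}+(1-2\e)\D1_{\{\delta>T\}}\Big)\zeta^2\eta^2\\
\le\int\Big(\frac{1_{\{\delta\le T\}}}{1-\e}+\frac{1_{\{\delta>T\}}}{\e}\Big)m\,|\nabla(\zeta\eta)|^2.
\end{multline}
Where $\delta\ge100\lambda^{-1}\log\bar\rho$, we have $m\le C\bar\rho^{-101}$. This region and $\{\rho\le2L\}$ contribute $o(1)(\B+R^{-2})$ to the right-hand side. The same bound applies to all the errors $O(\bar\rho^{-101})$ below.

We only compare points at distance $O(\log^2\bar\rho)$, between which $\eta$ and $\bar\rho$ vary by a factor $1+o(1)$. Also, in any term whose coefficient is bounded by a negative power of $\bar\rho$, we can exchange $\phi$ with its local averages on the same sheet. By the Poincar\'e inequality, this costs a factor $1+\e$ and an additive error $o(1)\int|\nabla\phi|^2\eta^2$.

\textbf{Step 2.} Consider two adjacent sheets at distance $d\le300\lambda^{-1}\log\bar\rho$, say with $u>0$ between them. Center the coordinates $(x',t)$ at a point equidistant from them, with $t$ normal to one of the two. The integral in $x'$ of the kernel of $(\lambda^2-\Delta)^{-1}$ is $e^{-\lambda|t|}/(2\lambda)$. So Lemma~\ref{decay}, \eqref{angle}, \eqref{c0} and dominated convergence give
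\begin{equation}\label{mid}
e^{\lambda d/2}(1-v)\longrightarrow2c_0\cosh(\lambda t)\,e_1(y)\qquad\text{as }L\to\infty,
\end{equation}
locally uniformly with all $x$-derivatives. We claim that, for a constant $t_0>0$ and for $K=K(\e)$ large,
\begin{gather}
m\le Ce^{-\lambda d}(t^2+o(1))\quad\text{in }B_1,\qquad
\int_{B_1'\times\pm(t_0,2t_0)}\D\ge ce^{-\lambda d},\label{rough}\\
\int_{B_K'\times(-K,K)}\D\ge(1-\e)\,4\lambda c_1\sigma\,|B_K'|\,e^{-\lambda d}.\label{sharp}
\end{gather}
The first bound is clear from \eqref{mid}. Testing the equation of $\varphi$ with a squared cutoff divided by $\varphi$, we get $\int_{B_2\times(0,1)}y^a|\nabla\log\varphi|^2\le C$. Since
\[
\D\ge\int_0^1y^a\Big(\tfrac12v_{tt}^2-v_t^2|\nabla\log\varphi|^2\Big)dy,
\]
the integral in \eqref{rough} is at least $(ct_0-Ct_0^2)e^{-\lambda d}$. This proves \eqref{rough}.

If $\xi$ is supported over the box in \eqref{sharp}, we expand $\int y^a\varphi^2|\nabla(|\mathbf s|+\xi/\varphi)|^2\ge0$ on this box. We find that the left-hand side of \eqref{sharp} is at least $-2Q(|\nabla_xv|,\xi)-Q(\xi)$. Let $e^{\lambda d/2}\xi$ be a fixed approximation of $2\lambda c_0e^{-\lambda|t|}e_1(y)$, smooth and compactly supported in $x$. We have $(\lambda^2-\partial_t^2)|\sinh\lambda t|=-2\lambda\delta_0$. So, by \eqref{mid}, the lower bound per unit area is as close as we wish to
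\[
(16\lambda^3c_0^2-8\lambda^3c_0^2)e^{-\lambda d}=4\lambda c_1\sigma e^{-\lambda d}.
\]
This proves \eqref{sharp}.

\textbf{Step 3.} We bound the right-hand side of \eqref{split}. At distance more than $2\e_1$ from the equidistant hypersurfaces, $|\nabla\zeta|^2$ is at most $1+o(1)$ times the mollification of $|\nabla\phi|^2\circ\pi$. On each normal segment, $\int_{|t|\le T}m\le\sigma+o(1)$, and the rest contributes at most $\e^2$. Hence this region contributes at most
\[
\int_{Z_L}\big((1+C\e)\sigma|\nabla\phi|^2+CR^{-2}\phi^2\big)\eta^2.
\]
In the remaining strips, $|\nabla\zeta|\le C(\phi_1+\phi_2)/\e_1$, where $\phi_1,\phi_2$ are local averages of $\phi$ on the two sheets. By the first bound in \eqref{rough}, such a strip costs $C\e^{-1}\e_1e^{-\lambda d}(\phi_1^2+\phi_2^2)\eta^2$ per unit area. By the second one, this is absorbed by a quarter of $\e\int\D\zeta^2\eta^2$ if $\e_1\ll\e^2$.

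\textbf{Step 4.} We bound the left-hand side of \eqref{split} from below. A second quarter of $\e\int\D\zeta^2\eta^2$ gives the first term of \eqref{S}. By \eqref{rough}, a third one gives $c\int V\phi^2\eta^2$.

In the unit neighborhood $U_x$ of $D_x$ we have $|\nabla_xv|\ge c$. By the trace and Poincar\'e inequalities, $\int_{U_x}\A$ controls the squared $L^2$ oscillation of $\nabla u/|\nabla u|$ on unit balls. Interpolating with the bounds on higher derivatives, we get $\bar A^2\le\bar\rho^{\,0.01}\int_{U_x}\A+\bar\rho^{-101}$. So the last quarter controls any fixed multiple of $\int J\phi^2\eta^2$.

By \eqref{Alow}, the term with $\A$ gives $(1-C\e)\sigma\int|A|^2\phi^2\eta^2$, up to errors absorbed by the terms just found. Finally, we average \eqref{sharp} over the equidistant hypersurfaces. On each box $\zeta$ is a convex combination of averages of $\phi$ on the two sheets. Assigning half of the result to each sheet, we obtain $(1-C\e)2\lambda c_1\sigma\int V\phi_*^2\eta^2$. Dividing by $(1-C\e)\sigma$, we arrive at \eqref{S}.
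\end{proof}

\section{Estimates for close sheets}\label{s5}

Stability is preserved by adding variables, so it suffices to prove Theorem~\ref{stable} for $n=7$. In Sections~\ref{s5}--\ref{s7} we assume that $n=7$ and that $\rho$ is finite. We fix $b=10^{-3}$, and we use \eqref{S} with $\e=b$ unless we say otherwise. The function $\chi_0$ equals $1$ on $[0,1]$, vanishes on $[2,\infty)$ and is linear in between. We also set
\[
\M=V+J+\bar\rho^{-100},\qquad f_1(\rho)=\min\big\{1,(\Lambda^{1+2b}/\rho)^{100}\big\},\qquad f(\ell)=\min\big\{1,e^{-\frac74\lambda(\ell-\Lambda)}\big\}.
\]

\begin{proposition}\label{gap}
Let $L$ be large, $\Lambda\ge\Lambda_0(L)$ and $R\ge R_0(L,\Lambda)$. Then
\begin{multline}\label{II}
\int_{Z_L}\M f^2\eta^2+\frac1\Lambda\int_{Z\cap\{\ell<\Lambda,\ \rho>\Lambda^{1+2b}\}}|\nabla\ell|^2\eta^2\\
\le C_L\int_{\R^n}\rho^{-2+2b}f_1^2\eta^2\,dx+C_{L,\Lambda}R^{-2}.
\end{multline}
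\end{proposition}

\begin{proof}
We denote by $\mathcal O$ any quantity bounded as the right-hand side of \eqref{II}. In particular $\B=\mathcal O$.

\textbf{Step 1.} In $Z_{2L}\cap\{\ell<2\rho^{1-b}\}$, the function $\ell$ is locally the minimum of at most two functions $d$, each being the distance to an adjacent sheet. In the ambient space we have $\Delta d(x)\le-(H\nu)(x^*)\cdot\nabla d$, $|D^2d|\le C/\rho$ and $D^2d\,\nabla d=0$. Hence, along $Z$,
\[
\Delta d\le\big((H\nu)(x)-(H\nu)(x^*)\big)\cdot\frac{x-x^*}{|x-x^*|}+\frac{C}{\rho}|\nabla d|^2.
\]
We apply \eqref{H} at $x$ and at $x^*$. At $x^*$, the interaction with the sheet on the far side has a favorable sign, and absorbs its own $o(1)$ error. Therefore, in the sense of distributions,
\begin{equation}\label{ell}
\Delta\ell\le(2c_1+o(1))V+\Rem(x)+\Rem(x^*)+C\rho^{-1}|\nabla\ell|^2+C\bar\rho^{-101}.
\end{equation}
By \eqref{angle}, the map $x\mapsto x^*$ has Jacobian $1+o(1)$, and it is at most two-to-one. Also $\ell(x^*)\le\ell(x)$.

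\textbf{Step 2.} Let
\[
\phi=\max\{f,f_1\},\quad\chi=\chi_0\Big(\frac{\ell}{\rho^{1-b}}\Big)\Big(1-\chi_0\Big(\frac\rho{2L}\Big)\Big),\quad
\psi=f^2\Big(1+\ell^{-b/2}+\frac{(1-\ell/\Lambda)_+}{100}\Big),
\]
and
\[
X=\int_{\{\ell>\Lambda\}}f^2|\nabla\ell|^2\chi\eta^2,\qquad Y=\int_{\{\ell<\Lambda\}}|\nabla\ell|^2\chi\eta^2.
\]
For $\Lambda$ large, $f\le f_1$ wherever $\ell\ge\rho^{1-b}$. For $L$ large, $\psi\le1.02f^2$.

We test \eqref{ell} with $\psi\chi\eta^2$. The derivative of $\ell^{-b/2}$ absorbs $C\rho^{-1}|\nabla\ell|^2$, because $\rho\ge(\ell/2)^{1+b}$. Outside $\{\rho\le4L\}$, the term with $\nabla\chi$ is at most $Cf_1^2\eta^2/\ell$, and it is supported where $\ell$ is comparable to $\rho^{1-b}$. Normal segments of length $\ell/4$ are disjoint, so its integral is $\mathcal O$. Here, and in the change of variable $x\mapsto x^*$, the region $\ell\ge R$ contributes at most $C_\Lambda R^{-2}$, and elsewhere $\eta$ varies by a bounded factor. Using Young's inequality for the term with $\nabla\eta$, we find
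\[
3.4\lambda X+\frac{Y}{200\Lambda}\le2.1c_1\int Vf^2\chi\eta^2+\int_{Z_L}\big(o(1)J+C_\Lambda R^{-2}\big)\phi^2\eta^2+\mathcal O.
\]
On the other hand, $\phi_*\ge f$ on the support of $\chi$, and $\chi=1$ where $f>f_1$. So \eqref{S} gives
\[
2\lambda c_1\int Vf^2\chi\eta^2+\int_{Z_L}(cV+J)\phi^2\eta^2\le3.07\lambda^2X+CR^{-2}\int_{Z_L}\phi^2\eta^2+\mathcal O.
\]
We multiply this by $1.1/\lambda$ and add it to the previous inequality. The result is
\[
\int_{Z_L}(V+J)\phi^2\eta^2+\frac Y\Lambda\le C_\Lambda R^{-2}\int_{Z_L}(f^2+f_1^2)\eta^2+\mathcal O.
\]
The term with $f_1$ is at most $\B$ for $R$ large. Since $f^2\le C_\Lambda V^{7/2}$, we have $C_\Lambda R^{-2}f^2\le\frac12Vf^2+C'_\Lambda R^{-9}$. Finally $\int_{Z_L}\eta^2\le CR^7$, and \eqref{II} follows.
\end{proof}

The next result is the only place where Theorem~\ref{HLW} is used.

\begin{proposition}\label{near}
There are constants $L_0,K_0$ such that $\dist(x,\{\rho\le L_0\})\le K_0\rho(x)$ for every $x\in\R^7$.
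\end{proposition}

\begin{proof}
By iteration, it suffices to show that if $\rho(x)$ is large, then $\rho\le\rho(x)/2$ somewhere in $B_{K\rho(x)}(x)$, for a constant $K$. If this fails, there is a sequence of solutions with $r=\rho(0)\to\infty$ and $\rho>r/2$ in $B_{jr}$, with $j\to\infty$.

We claim that $V\le r^{-1.01}$ in $B_{jr/2}$. If this fails at $x_0$, then by \eqref{angle} we have $V\ge cr^{-1.01}$ on a disc of radius $r^{0.49}$ around $x_0$. We apply \eqref{II} with $L$ and $\Lambda$ fixed and $R=r^{0.99}$. Since $\M f^2\ge V^{9/2}$, we get $cr^{2.94-4.545}\le Cr^{-1.98}$, which is false.

Some $z\in Z\cap B_{2r}$ violates \eqref{rho} with $2r$ in place of $r$. By the claim, this means that $|A(z)|>1/(2r)$. Also, $|H|+|\nabla H|\le Cr^{-1.01}$ by \eqref{H}. Hence the hypersurfaces $(Z-z)/r$ have bounded curvature on larger and larger balls, and their mean curvature tends to $0$ in $C^{0,1/200}$. Their intrinsic balls centered at the origin converge in $C^2$ to a complete, two-sided minimal immersion which is not flat.

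We transplant a compactly supported test function from the limit to $Z$, and we extend it by zero. We apply \eqref{S} with $\phi_0=0$ and any $\e>0$, and let $R\to\infty$. Where $\dist(\cdot,\operatorname{supp}\phi)\le2\rho$ we have $\rho\ge c(r+|x|)$, so the error is $O(r^{-93})$. It follows that the limit is stable, contradicting Theorem~\ref{HLW}.
\end{proof}

By a covering argument, Proposition~\ref{near} gives
\begin{equation}\label{count}
\int_{\{\rho\le t\}}\eta^2\,dx\le Ct^7\int_{\{\rho\le L_0+1\}}\eta^2\,dx\le Ct^7\B\qquad\text{for }1\le t\le R.
\end{equation}
We sum over dyadic values of $t$. By Lemma~\ref{bad}, for $L$ large and a constant $C$ independent of $L$,
\begin{equation}\label{BD}
\B\le C\int_{\{\rho<L\}}\D\eta^2\,dx+CR^{-2}.
\end{equation}
Similarly, since $(1+2b)(5+2b)<5.014$,
\begin{equation}\label{IIb}
\text{the right-hand side of \eqref{II} is at most }C_L\Lambda^{5.014}\B+C_{L,\Lambda}R^{-2}.
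\end{equation}

\section{The inequality for the touching balls}\label{s6}

We first show that two large touching balls force regularity at nearly their scale.

\begin{proposition}\label{allard}
Let $|e|=1$. If $u>0$ in $B_t(x+te)$ and $u<0$ in $B_t(x-te)$, then $\ell(x)\ge t^{1-o(1)}$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $x=0$, and let $e$ be the direction of $x_n$. By Lemma~\ref{ball}, $\rho(0)\to\infty$. By \eqref{angle}, another sheet at distance less than $c\min\{\rho(0),t\}$ would enter one of the balls. So it suffices to bound $\rho(0)$ from below.

Let $z$ be a point of $\{\rho\le L_0\}$ closest to the origin, and let $r_0=|z|$. Then $r_0\to\infty$, and by Proposition~\ref{near}
\begin{equation}\label{inside}
K_0\rho(x)\ge r_0-|x|.
\end{equation}
Suppose that $r_0\le t^{1-2\e}$ for some $\e\in(0,1/4)$. We fix small constants $\vartheta,\theta_*>0$ and set
\[
r_k=\vartheta^kr_0,\qquad\theta_k=r_k^{1-\e}r_0^{-\e}.
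\]
As long as $\theta_k\ge\theta_*$, we have $r_k\to\infty$ and $\theta_k/r_k\to0$, uniformly in $k$. Let $e'=z'/|z'|$. We claim that, up to the first $k$ with $\theta_k<\theta_*$, there are heights $b_k$ such that in $B'_{r_k}(z')\times(b_k-r_k,b_k+r_k)$:
\begin{itemize}
\item[(i)] $\pm u>0$ for $\pm(x_n-b_k)>\theta_k$;
\item[(ii)] $Z$ is a single graph over the disc of radius $r_k/8$ centered at $z'-r_ke'/2$.
\end{itemize}
Since $\delta(z)\le L_0$, property (i) keeps $|z_n-b_k|\le\theta_k+L_0$.

For $k=0$, (i) holds with $b_0=0$, thanks to the two balls. By \eqref{inside}, over $B'_{0.9r_0}$ the set $Z$ consists of nearly horizontal graphs. Their number is constant, and it equals one over the origin. This gives (ii).

Suppose that the inductive step fails along a sequence with $t\to\infty$. We rescale at $(z',b_k)$ and consider the functions $h^\pm$ of Lemma~\ref{visc}. Let $D=B'_{1/2}(-e'/2)$. By \eqref{inside}, $\rho\ge cr_k$ at the zeros lying over a compact subset of $D$. By (i), (ii) and connectedness, these zeros form a single graph. By \eqref{iso}, its mean curvature is $o(\theta_k/r_k^2)$. So the rescaled graphs are equicontinuous, and $h^+=h^-$ in $D$.

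The subharmonic function $h^+-h^-$ takes values in $[0,2]$ and vanishes in $D$, with $0\in\partial D$. A radial barrier gives $h^+-h^-\le C|\xi|$. Hence its Riesz measure, which dominates those of $h^+$ and $-h^-$, has mass at most $Cs^5$ in $B_s'\subset\R^6$. The Riesz representation then yields
\[
|h^\pm(\xi)-h^+(0)|\le C\vartheta\log(1/\vartheta)\qquad\text{for }|\xi|\le2\vartheta.
\]
For small $\vartheta$ this is less than $\vartheta^{1-\e}$. So (i) and (ii) hold for $k+1$, and the claim is proved.

At the last index, Lemma~\ref{ball} gives $|u-g(x_n-b_k)|\le C\theta_*+o(1)$ in $B_{r_k/4}(z)$. For small $\theta_*$, this implies $\rho(z)>L_0$, a contradiction.
\end{proof}

For $x\in Z_L$, let $A_1\ge\dots\ge A_6$ be the principal curvatures, and define
\[
k_\pm(x)=\sup_{p\in Z\setminus\{x\}}\frac{\pm2\nu(x)\cdot(p-x)}{|p-x|^2}.
\]
With $\Upsilon(t)=t_++t_+^{1+b}$, we set
\[
\kappa_+=\max\{k_+,\Upsilon(A_1)\},\quad\kappa_-=\max\{k_-,\Upsilon(-A_6)\},\quad
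\frac1\tau=\kappa=\max\{\kappa_++\kappa_-,\,1.1\kappa_+,\,1.1\kappa_-\}.
\]
The two balls of radius $\tau$ tangent to $Z$ at $x$ contain no zeros. So, by Proposition~\ref{allard}, $\tau$ is finite and
\begin{equation}\label{tl}
\tau\ge c\ell,\qquad\text{and}\qquad\ell\ge\tau^{1-o(1)}\ \text{ as }\tau\to\infty.
\end{equation}

\begin{proposition}\label{reach}
Let $L_1$ be large in terms of $L$. In $\{L_1<\tau<R\}$ we have $|\nabla\log\tau|\le C$ and, in the sense of distributions,
\begin{equation}\label{R}
\Delta\log\tau+0.8\,|\nabla\log\tau|^2\le(1+b)|A|^2+\tau^{-0.48}\big(\M+\M\circ p_++\M\circ p_-\big).
\end{equation}
Here $p_\pm$ are injective maps into $Z_L$, defined on measurable subsets, outside which the corresponding term is omitted. They are approximately differentiable with Jacobian at least $\tau^{-0.01}$, and they satisfy $|p_\pm(x)-x|+\tau(p_\pm(x))\le C\tau(x)$.
\end{proposition}

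\begin{proof}
The functions $k_\pm$, $A_1$ and $-A_6$ are locally suprema of functions with bounded $C^2$ norm. So they are locally semiconvex, and so are $\kappa$ and $\log\kappa$. It is therefore enough to prove \eqref{R} at the points where all these functions are twice differentiable. We work in an orthonormal frame of principal directions. We claim that, if $\kappa_+\ge\kappa/11$, then
\begin{equation}\label{one}
\Delta\kappa_++(1+o(1))|A|^2\kappa_+\ge(2-o(1))\sum_i\frac{(\partial_i\kappa_+)^2}{\kappa_+-A_i+b\kappa}-o(1)\,\kappa\tau^{-0.48}(\M+\M\circ p_+).
\end{equation}

\textbf{Step 1.} Suppose that $\kappa_+=\Upsilon(A_1)$. Write $Z$ as a graph $h$ over its tangent plane. We use the inequality $k_+\le A_1+A_1^{1+b}$ at the points over $\pm\tau^{1-b/2}$ times the first principal direction. By Taylor's formula, \eqref{iso} and \eqref{tl}, we get $|h_{111}|\le\tau^{-2-b/2+o(1)}=o(\kappa^2)$.

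Extend the first principal direction $\mathbf e_1$ to a unit field $\mathbf e$, with $\nabla_1\mathbf e=\sum_{j>1}q_j\mathbf e_j$ and $\nabla_i\mathbf e=0$ for $i>1$ at the point. By the Simons and Codazzi identities,
\[
\Delta\big(A(\mathbf e,\mathbf e)\big)=\nabla_{11}H+HA_1^2-|A|^2A_1+\sum_{j>1}\big(4q_jh_{11j}-2q_j^2(A_1-A_j)\big).
\]
We choose $q_j=h_{11j}/(\kappa_+-A_j+b\kappa)$. By \eqref{iso}, the first two terms are $o(\kappa^3)$, and so is $h_{111}^2/(b\kappa)$. The function $\Upsilon(A(\mathbf e,\mathbf e))$ touches $\kappa_+$ from below. Since $\Upsilon$ is convex, $\Upsilon'=1+o(1)$ and $|A|\ge c\kappa$, we obtain \eqref{one} without the last term.

\textbf{Step 2.} Suppose that $\kappa_+=k_+=:k$. Then $k-(A_1)_+\ge c\kappa^{1+b}$, so $S:=k\,\mathrm{Id}-A(x)\ge c\kappa^{1+b}$. By \eqref{iso}, the quotient defining $k$ is at most $(A_1)_++\tau^{-1-2b+o(1)}$ for $|p-x|\le\tau^{1-2b}$. So the supremum is attained at a point $p=x+z$ with
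\[
\tau^{1-2b}\le|z|\le C\tau.
\]
The points $x$ and $p$ lie on the boundary of a ball of radius $1/k$ contained in $\{u>0\}$. By Lemma~\ref{ball}, we have $p\in Z_L$, $\nu(p)=\nu(x)-kz$, and
\[
0\le\bar S:=k\,\mathrm{Id}-A(p)\le C\kappa.
\]
Also $\tau(p)\le1/k$.

We now follow the computation of \cite{An,Br}. The function $\Psi(x,p)=\frac12k(x)|p-x|^2-\nu(x)\cdot(p-x)$ is nonnegative on $Z_L\times Z$ and vanishes at our pair. Its first derivatives in $x$ give
\begin{equation}\label{first}
2z/|z|^2=k\nu(x)+S^{-1}\nabla k.
\end{equation}
At $p$ we use the frame obtained from the one at $x$ by reflection across $z^\perp$. Using \eqref{first} and $\Delta\nu=-\nabla H-|A|^2\nu$, we find $\nabla_p^2\Psi=\bar S$, $\nabla_x\nabla_p\Psi=-S$ and
\[
\Delta_x\Psi=\tfrac12|z|^2\big(\Delta k+|A|^2k-k^2H\big)-2\nabla k\cdot z+\nabla H\cdot z+\tr S.
\]
Since $\sum_i(\partial_{x_i}+\partial_{p_i})^2\Psi\ge0$, it follows that
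\[
\Delta k+|A|^2k\ge2\sum_i\frac{(\partial_ik)^2}{k-A_i}+k^2H(x)+\frac2{|z|^2}\big(H(p)-H(x)-\nabla H(x)\cdot z\big).
\]
By \eqref{H} and \eqref{tl}, $|H|\le C\M$ on $Z_L$, and $|\nabla H(x)|\le\tau^{-0.49+o(1)}\M(x)$. This gives \eqref{one}, with $p_+(x)=p$.

By \eqref{first}, the maximizer $p$ is unique, and it is an approximately differentiable function of $x$. Differentiating $\nu(p)=\nu(x)-kz$ gives $\bar S\,dp=S\,dx$. So the Jacobian is at least $c\tau^{-6b}$. If $p_+(\tilde x)=p_+(x)$, the two balls are tangent at $p$ from the same side and contain no zeros, so they coincide. If $\tilde x\ne x$, then $\tilde x$ would be a second maximizer for $x$. Thus $p_+$ is injective.

\textbf{Step 3.} Inequality \eqref{one} also holds for $\kappa_-$, with $-A_i$ in place of $A_i$. If $\kappa=\kappa_++\kappa_-$, then $\kappa_\pm\ge\kappa/11$, and the two denominators add up to $(1+2b)\kappa$. By the Cauchy--Schwarz inequality, the sum of the gradient terms is at least $\frac{2-o(1)}{1+2b}|\nabla\kappa|^2/\kappa$.

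If instead $\kappa=1.1\kappa_+$, then $\kappa_+-A_i\le\kappa_++\kappa_-\le\kappa$. We multiply \eqref{one} by $1.1$, and the gradient term is at least $\frac{2-o(1)}{1.1(1+b)}|\nabla\kappa|^2/\kappa$. The remaining case is symmetric. The coefficient always exceeds $1.8$, which proves \eqref{R}. The gradient bound follows from \eqref{iso} and \eqref{first}.
\end{proof}

\section{Symmetry of stable solutions}\label{s7}

\begin{proof}[Proof of Theorem~\ref{stable}]
We assume that $n=7$ and that $\rho$ is finite, and we look for a contradiction. We take $x_0=0$, and we choose $L\ll L_1\ll L_2\ll\Lambda\ll R$ in this order. On $Z_L$ we set
\[
\Phi=\min\{1,(L_2/\tau)^{2.3}\},\qquad\chi=\chi_0(2\ell/\Lambda),
\]
and
\[
X=\int_{\{\tau>L_2\}}\Phi^2|\nabla\log\tau|^2\chi^2\eta^2,\qquad Y=\int_{Z_L}\Phi^2\big(|\nabla\chi|^2+R^{-2}\chi^2\big)\eta^2.
\]
By \eqref{tl}, $\Phi\chi=1$ where $\rho\le5L$, and we extend it by $1$ to all of $Z$. Also $\tau\le\Lambda^{1+b}$ on the support of $\chi$, and $\tau\ge c\Lambda$ where $\chi<1$. Since $2.3^2=5.29$, from \eqref{S} and \eqref{BD} we get
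\begin{equation}\label{f1}
c\B+\int_{Z_L}(|A|^2+c\M)\Phi^2\chi^2\eta^2\le5.31X+CY+CR^{-2}.
\end{equation}

Let $\psi(\tau)=\Phi^2$ for $\tau\ge L_2$, and $\psi=(\tau/L_2)^{1/2}$ on $[3L_1,L_2]$. Let $\psi=0$ for $\tau\le2L_1$, and let it be linear on $[2L_1,3L_1]$. Then $\psi\le\Phi^2$. The quantity $0.8\psi-\tau\psi'$ equals $5.4\psi$ for $\tau>L_2$, and $0.3\psi$ on $(3L_1,L_2)$. Where $\tau\le3L_1$, the function $\rho$ is bounded in terms of $L_1$, because $V\le C/\rho$. Testing \eqref{R} with $\psi\chi^2\eta^2$, we thus find
\begin{equation}\label{f2}
5.39X\le(1+b)\int_{Z_L}|A|^2\Phi^2\chi^2\eta^2+CY+C_{L_1}L_2^{-1/2}\B+I,
\end{equation}
where $I$ comes from the last term in \eqref{R}. By the area formula for $p_\pm$,
\[
I\le CL_1^{-0.47}\int_{Z_L}\M\Phi^2\chi^2\eta^2+C_{L_2}\Lambda^{-4.6-0.47}\int_{Z_L\cap\{\ell\le\Lambda^{1+2b}\}}\M\eta^2.
\]
The two terms correspond to the regions $\chi=1$ and $\chi<1$, after the change of variable. We use \eqref{II} and \eqref{IIb} with $\Lambda^{1+2b}$ in place of $\Lambda$. They show that the last integral is at most $C_L\Lambda^{5.03}\B+C_\Lambda R^{-2}$.

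It remains to estimate $Y$. Since $\M\ge e^{-\lambda\Lambda}$ on the support of $\chi$, we have $R^{-2}\int\chi^2\eta^2\le C_\Lambda R^{-2}(\B+1)$. The gradient of $\chi$ is supported in $\{\Lambda/2\le\ell\le\Lambda\}$. On the part where $\rho>\Lambda^{1+2b}$, we use \eqref{II} and \eqref{IIb}. On the other part, we use $|\nabla\ell|\le1$, the disjoint normal segments of length $\Lambda/8$, and \eqref{count}. In both cases $\int|\nabla\ell|^2\eta^2\le C_L\Lambda^{6.014}\B+C_\Lambda R^{-2}$. Therefore
\[
Y\le C_{L,L_2}\Lambda^{-4.6-2+6.014}\B+C_\Lambda R^{-2}(\B+1).
\]

We multiply \eqref{f1} by $1+b$ and add \eqref{f2}. For $L_1$ large, the result is
\[
c\B\le\big(C_{L_1}L_2^{-1/2}+C_{L,L_2}\Lambda^{-0.04}+C_\Lambda R^{-2}\big)\B+C_\Lambda R^{-2}.
\]
Once $L_2$ and $\Lambda$ are fixed large enough, this gives $\B\le CR^{-2}$ for all large $R$. But $\B$ is positive and increasing in $R$. This contradiction shows that $\rho\equiv\infty$, so $v$ is $\pm1$ or a layer.
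\end{proof}

\section{Symmetry of monotone solutions}\label{s8}

In this section $n=8$ and $\partial_8u>0$. Then $\partial_8v$ is a positive solution of the linearized problem, so $v$ is stable. For the same reason, the case $n\le7$ of Theorem~\ref{monotone} follows from Theorem~\ref{stable}. By Lemma~\ref{decay} the set $Z$ is not empty, and we assume that $0\in Z$.

Let $\|\cdot\|$ be the norm of $L^2((0,1),y^a)$. The energy of \eqref{main} over $U\subset\R^8$ is
\[
\mathcal E(w,U)=\int_U\Big(\tfrac12\|\nabla_xw\|^2+\mathbb W(w(x,\cdot))\Big)dx,\qquad\mathbb W(f)=\tfrac12\|f'\|^2+W(f(0)).
\]
We only consider functions with values in $[-1,1]$. For them, $\mathbb W(f)$ is comparable to the squared distance from $f$ to $\{\pm1\}$ in $H^1((0,1),y^a)$. Hence, for $0\le t\le1$,
\begin{equation}\label{glue}
\mathbb W(tf+(1-t)\tilde f)\le C\big(\mathbb W(f)+\mathbb W(\tilde f)+\|f-\tilde f\|^2\big).
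\end{equation}
Let $\sigma_*>0$ be the infimum of the energy of one-dimensional profiles equal to $\pm1$ near $\pm\infty$.

\begin{lemma}\label{flat}
The solution $v$ minimizes $\mathcal E$ under compactly supported perturbations. Every sequence $r_j\to\infty$ has a subsequence along which $u(r_j\cdot)\to\operatorname{sign}(e\cdot x)$ in $L^1_{\rm loc}$, for some unit vector $e$, and $Z/r_j\to e^\perp$ locally in the Hausdorff sense.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We argue as in \cite{AAC,JM}. Let $v^t$ be the translate of $v$ by $t$ in the variable $x_8$, and let $v^\pm$ be the limits as $t\to\pm\infty$. Consider a competitor of the form $w=v^{\theta(x,y)}$, with $\theta$ bounded and compactly supported. The functional
\[
\theta\mapsto\int y^a\Big(\tfrac12|\nabla v^t|^2+\partial_tv^t\,\nabla v^t\cdot\nabla\theta\Big)\Big|_{t=\theta}+\int_{\{y=0\}}W(v^\theta)
\]
has identically vanishing first variation, because each $v^t$ solves \eqref{main}. So the energy of $w$ exceeds that of $v$ by $\frac12\int y^a(\partial_tv^t)^2|\nabla\theta|^2\ge0$. Approximating $w$ by $(1-\e)w+\e v$, we see that $v$ minimizes among all competitors with $v^-\le w\le v^+$.

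The limits $v^\pm$ are stable solutions in $\R^7$. By Theorem~\ref{stable}, they are $\pm1$ or layers. The argument just given shows that layers are minimizers. So replacing $w$ by $\max\{w,v^-\}$, and then taking the minimum with $v^+$, does not increase the energy. Thus $v$ is a minimizer.

\textbf{Step 2.} We prove density estimates in the spirit of \cite{CC}. For balls centered at a zero of $u$, let $\mathcal E(r)=\mathcal E(v,B_r)$ and $\Psi(r)=\mathcal E(r)+\int_{B_r}\|1-v\|^2$. Notice that $\mathcal E(1)\ge c$. We compare $v$ with the constant $1$, using \eqref{glue} in a unit shell. For $r\ge1$ this gives
\[
\mathcal E(r)\le C\big(\Psi(r+1)-\Psi(r)\big)\le Cr^7.
\]
Let $\bar v(x)$ be the weighted mean of $v(x,\cdot)$. The energy density controls $|\nabla\bar v|^2+(1-\bar v^2)^2$. Also $\Psi(r)\le C\mathcal E(r)+C|\{\bar v<-1/2\}\cap B_r|$. By the coarea formula and the relative isoperimetric inequality, either $\Psi(r)\ge cr^8$ or $\Psi(r)\le C\mathcal E(r)^{8/7}$. In the second case $\Psi(r+1)^{1/8}\ge\Psi(r)^{1/8}+c$. By induction, $\Psi(r)\ge cr^8$. The same applies to $-v$, so
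\begin{equation}\label{dens}
\int_{B_r}\|1\pm v\|^2\ge cr^8\qquad\text{for large }r.
\end{equation}

\textbf{Step 3.} By the energy bound, $\bar v-\bar v^3/3$ is bounded in $BV_{\rm loc}$ after rescaling. So a subsequence of $v(r_jx,y)$, and of its trace, converges to $\chi_\Omega-\chi_{\R^8\setminus\Omega}$ for some set $\Omega$.

This set minimizes the perimeter, by the argument of Modica~\cite{Mo}, whose three ingredients are available. First, on almost every line each transition costs at least $\sigma_*-o(1)$. Taking locally the supremum over directions, we get the lower bound $\sigma_*\operatorname{Per}(\Omega)$. Second, nearly optimal profiles composed with a signed distance give recovery sequences. Third, \eqref{glue} allows us to join a recovery sequence to $v$ across a unit shell, chosen by averaging, at a cost $o(r_j^7)$.

By \eqref{dens} and Lemma~\ref{decay}, $Z/r_j$ converges to $\partial\Omega\ni0$. Since $\chi_\Omega$ is monotone in $x_8$, the Bernstein theorem for generalized minimal graphs over $\R^7$ shows that $\Omega$ is a half-space, see \cite[Chapters 16--17]{Gi}.
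\end{proof}

\begin{proof}[Proof of Theorem~\ref{monotone}]
By Lemma~\ref{ball}, it suffices to show that $Z$ lies in a hyperplane. Suppose it does not, and let $\theta(r)=\min_{|e|=1}\sup_{Z\cap B_r}|x\cdot e|$. Then $\theta(r)\ge c>0$ for large $r$, while $\theta(r)/r\to0$ by Lemma~\ref{flat}.

\textbf{Step 1.} We choose $r=r_j\to\infty$ such that $\theta(t)/t\le2\theta/r$ for all $t\ge r$, where $\theta=\theta(r)$. By Lemma~\ref{flat}, the optimal hyperplanes at two consecutive dyadic scales above $r$ form an angle $O(\theta/r)$. So, after a rotation,
\[
|x_8|\le C\theta(1+|x'|/r)^{3/2}\qquad\text{on }Z\cap B_{r^2/\theta}.
\]
In this ball, $u$ is positive above this region and negative below it. Let $\theta h_j^+(\xi)$ and $\theta h_j^-(\xi)$ be the heights of the highest and of the lowest of these zeros over $x'=r\xi$. Up to a subsequence, Lemma~\ref{visc} gives a subharmonic $h^+$ and a superharmonic $h^-\le h^+$ in $\R^7$, both $O((1+|\xi|)^{3/2})$.

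We show below that $h^+=h^-$ almost everywhere. Then the subharmonic function $h^+-h^-$ vanishes identically. So $h^+$ is harmonic, hence linear. It follows that $\theta(r)=o(\theta)$, which is absurd.

\textbf{Step 2.} Fix $K$ and $\e>0$. We claim that, outside a subset of $B_K'$ of measure $\e$, the function $h_j^-$ is touched from below by paraboloids whose opening does not depend on $j$, for $j$ large. We follow Mooney~\cite{Mn}.

Let $U=\min\{h_j^-,K'-|\xi|^2\}$, with $K'$ so large that $U=h_j^-$ in $B_K'$. Outside a fixed ball the minimum is the quadratic function, which defines $U$ in all of $\R^7$. Let $\Gamma_k$ be the supremum of the paraboloids with Hessian $-2^k\mathrm{Id}$ lying below $U$, and let $N_k=\{\Gamma_k<U\}$. For $k\ge k_0$, these sets decrease and lie in a fixed ball.

For almost every $\xi\in N_k$, take the paraboloid with Hessian $-2^{k+1}\mathrm{Id}$ tangent to $\Gamma_k$ at $\xi$. We raise it, by a positive amount, until it touches $U$ at some point $\xi'$. If $U(\xi')=h_j^-(\xi')$, the corresponding zero is touched by a ball of radius $2^{-k-1}r^2/\theta$ contained in $\{u<0\}$. By Lemma~\ref{ball}, $h_j^-$ is then smooth near $\xi'$, and $|D^2h_j^-(\xi')|\le C2^k$.

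In particular, all paraboloids touching $U$ from below at $\xi'$ have the same gradient there. Hence $\xi'\in N_k\setminus N_{k+1}$, since otherwise the raised paraboloid would lie below $\Gamma_k$. The vertex of the paraboloid is
\[
\xi+2^{-k-1}\nabla\Gamma_k(\xi)=\xi'+2^{-k-1}\nabla U(\xi').
\]
The first expression contracts distances at most by a factor $2$, and the second one has bounded Jacobian. So $|N_k\setminus N_{k+1}|\ge c|N_k|$, and the claim follows. The same holds for $h_j^+$, from above.

\textbf{Step 3.} In $B'_{Kr}\times(-r,r)$ we compare $v$ with a nearly optimal one-dimensional profile. By Lemma~\ref{decay} and \eqref{glue}, joining the two costs $O(\theta r^6)=o(r^7)$. So the energy of $v$ in this cylinder is at most $(\sigma_*+o(1))|B'_{Kr}|$.

Each vertical segment carries energy at least $\sigma_*-o(1)$. Suppose that $h_j^\pm$ are both touched at $\xi$ as in Step 2, and that $h_j^+(\xi)\ne h_j^-(\xi)$. By Lemma~\ref{ball}, the corresponding segment crosses two distant layers, so it carries at least $2\sigma_*-o(1)$. Hence these points $\xi$ form a set of measure $o(1)$.

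Thus, outside a subset of $B_K'$ of measure at most $3\e$, for infinitely many $j$ we have $h_j^+(\xi)=h_j^-(\xi)$, with both functions trapped between two paraboloids of bounded opening tangent at $\xi$. At such points $h^+(\xi)=h^-(\xi)$. Since $K$ and $\e$ are arbitrary, the proof is complete.
\end{proof}

\appendix
\section{A linear estimate}

Here we prove the estimate for the problem linearized at the layer that was used in Section~\ref{s3}. We write $x=(x',t)$.

\begin{lemma}\label{linear}
For every $\lambda'\in(0,\lambda)$ there are $\gamma\in(0,\lambda')$ and $C$ with the following property. Let $\omega(x)$ satisfy $\inf\omega>0$, $|\partial_t\log\omega|\le\lambda'$ and $|\nabla_{x'}\log\omega|\le\gamma$. Let $w$ be a bounded solution of \eqref{lin} with $c=W''(g(t))$ and $|f|\le\omega$, and let $P(x')=\sigma^{-1}\iint y^awG_t\,dt\,dy$. Then
\[
-\sigma\Delta P=\int_\R fg'\,dt\qquad\text{and}\qquad|w-PG_t|\le C\omega.
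\]
\end{lemma}

\begin{proof}
The identity follows by testing with $G_t$ times a function of $x'$. It implies $|\Delta P|\,G_t\le C\omega$. So $q=w-PG_t$ solves the same problem as $w$, with a right-hand side $O(y^a\omega)$ in the first equation.

Suppose that the estimate fails along a sequence with $\gamma\to0$. We normalize $q$ at a point where $|q|/\omega$ is nearly maximal. In the limit we get a nonzero solution $q$ of the homogeneous problem, with $|q|\le Ce^{\lambda'|t|}$. Either $c\equiv\mu$, or $c=W''(g)$ and $q(x',\cdot)$ is orthogonal to $G_t$ for each $x'$.

Take $M<\mu$ so close to $\mu$ that its first eigenvalue exceeds $\tilde\lambda^2$ for some $\tilde\lambda>\lambda'$, and let $\tilde e>0$ be the eigenfunction. For small $\e$, the functions $\tilde e(y)e^{\pm\tilde\lambda t}$, and their products with $\prod_{i<n}\cosh(\e x_i)$, are supersolutions wherever $c\ge M$. Comparison with them gives $q=0$ in the first case, and $|q|\le Ce^{-\tilde\lambda|t|}$ in the second.

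The quadratic form $Q$ of the layer, in $L^2(\R\times(0,1),y^a)$, has essential spectrum $[\lambda^2,\infty)$. Since $G_t>0$, its lowest eigenvalue is $0$ and it is simple. So $Q$ is coercive on the orthogonal complement of $G_t$. The bounded function $\Theta(x')=\iint y^aq^2\,dt\,dy$ therefore satisfies $\Delta\Theta\ge c\Theta$ with $c>0$. Hence it vanishes, a contradiction.
\end{proof}

\end{document}
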